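\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Af}{A^{\mathrm{free}}}

\title[Symplectic Invariance of the Pseudo-Effective Threshold]
{Symplectic Invariance of the Pseudo-Effective Threshold on
K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
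The pseudo-effective threshold of a compact K\"ahler manifold
$(X,\omega)$ is the supremum of those $t$ for which $[\omega]+tK_X$ is
pseudo-effective. It is finite exactly when $X$ is uniruled, and
Koll\'ar and Ruan showed that uniruledness is a symplectic property.
We prove that the value of the threshold is a symplectic invariant, in
every dimension. We compute it from genus $0$ Gromov-Witten
invariants, with a sharp error term. For polarized manifolds, both
geometric exponents of the Batyrev-Manin conjecture are therefore
symplectic invariants.
\end{abstract}

\maketitle

\section{Statement of Results}\label{sec-results}

Theorem \ref{thm-inv} shows that the time at which the minimal model
program with scaling collapses a manifold is a symplectic invariant.
Theorem \ref{thm-asym} gives a formula for this time.

Throughout, $X$ is a connected, compact complex manifold of dimension
$n\geq 1$, and $\omega$ denotes both a K\"ahler form and its class. A
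real $(1,1)$-class is pseudo-effective if it contains a closed positive
current. For $\beta\in H_2(X;\ZZ)$, the \textbf{area} of $\beta$ is
$\omega\cdot\beta$, and $c_1(\beta)$ denotes $-K_X\cdot\beta$.

\begin{defn}[Pseudo-effective threshold]
The \textbf{threshold} of $(X,\omega)$ is
$$
T(X,\omega):=\sup\{t\geq 0:\ \omega+tK_X \text{ is pseudo-effective}\}
\in(0,\infty].
$$
Its reciprocal $a(X,\omega)$ is the \textbf{Fujita invariant}.
\end{defn}

For a uniruled projective manifold and an ample class $\omega$, the
minimal model program with scaling of $\omega$ reaches a Mori fiber
space at time $T(X,\omega)$, \cite{BCHM}. In the program of Song and
Tian, this is also the time at which the K\"ahler-Ricci flow with
surgery should collapse, \cite{ST}. Finiteness of the threshold is
known to be a symplectic condition.

\begin{thm}\label{thm-known}
\textbf{1.} \cite{BDPP}, \cite{Ou}. The class $K_X$ is pseudo-effective
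if and only if $X$ is not uniruled. Equivalently, $T(X,\omega)$ is
finite if and only if $X$ is uniruled.

\noindent\textbf{2.} \cite[Theorem 4.2.10]{KLow},
\cite[Proposition 4.9]{Ruan}. Whether $X$ is uniruled depends only on
the symplectic deformation class of $\omega$.
\end{thm}

\begin{ques}\label{ques-main}
Does the symplectic manifold $(X,\omega)$ determine the number
$T(X,\omega)$?
\end{ques}

It does not determine the pseudo-effective cone. For suitable K\"ahler
forms, the Hirzebruch surfaces $\Sigma_0$ and $\Sigma_2$ are
symplectomorphic, and their cones do not correspond. Nevertheless the
answer is yes.

\begin{thm}[Invariance of the threshold]\label{thm-inv}
\textbf{1.} If compact K\"ahler manifolds $(X,\omega)$ and
$(X',\omega')$ are symplectomorphic, then $T(X,\omega)=T(X',\omega')$.

\noindent\textbf{2.} In that case $K_X+\omega$ is pseudo-effective,
resp. big, if and only if $K_{X'}+\omega'$ is.

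\noindent\textbf{3.} In a smooth family $(X_s,\omega_s)$ of compact
K\"ahler manifolds, $T(X_s,\omega_s)$ is continuous in $s$. It is
locally constant if the class of $\omega_s$ is locally constant.
\end{thm}

The formula for the threshold uses a single Gromov-Witten invariant in
each class.

\begin{defn}[Descendant classes and areas]
For $\beta\in H_2(X;\ZZ)$ with $c_1(\beta)\geq 2$, the \textbf{point
descendant} is
$$
p_\beta=p_\beta(X):=\langle\tau_{c_1(\beta)-2}(\pt)\rangle^X_{0,\beta}.
$$
Write $\GG(X)$ for the set of such $\beta$ with $p_\beta\neq 0$. For an
integer $m\geq 1$, the $m^{\text{th}}$ \textbf{descendant area} is
$$
A_m(X,\omega):=\inf\{\omega\cdot\beta:\ \beta\in\GG(X),\
c_1(\beta)\geq m\}.
$$
The infimum of the empty set is $\infty$.
\end{defn}

\begin{thm}[Growth of descendant areas]\label{thm-asym}
\textbf{1.} For every compact K\"ahler manifold $(X,\omega)$ and every
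$m\geq 1$,
$$
m\,T(X,\omega)\ \leq\ A_m(X,\omega)\ \leq\ (m+n)\,T(X,\omega).
$$
Here $n$ may be replaced by the fiber dimension of the rational
quotient of $X$.

\noindent\textbf{2.} Consequently,
$$
T(X,\omega)=\lim_{m\to\infty}\frac{A_m(X,\omega)}{m}
=\inf_{\beta\in\GG(X)}\frac{\omega\cdot\beta}{c_1(\beta)}.
$$
\end{thm}

\begin{rmk}
For $\CC\PP^n$ with lines of area $1$, the threshold is $1/(n+1)$ and
$A_m=\lceil m/(n+1)\rceil$. So each inequality is an equality for
infinitely many $m$.
\end{rmk}

Both sides are compared with free rational curves. For a projective
manifold, an \textbf{ample class} means an ample element of the real
N\'eron-Severi space $N^1(X)$.

\begin{defn}[Free classes]
A \textbf{rational curve} is a nonconstant morphism $f:\PP^1\to X$. It
is \textbf{free} if $f^*T_X$ is globally generated, and then its class
is a \textbf{free class}. For $X$ projective and $\omega$ ample,
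$\Af_m(X,\omega)$ is the least area of a free class $\beta$ with
$c_1(\beta)\geq m$, or $\infty$ if there is none.
\end{defn}

The set of free classes changes with the complex structure. For
example, $\GG(\Sigma_2)$ contains the sum of the negative section and a
fiber, which is not free. The least areas agree all the same.

\begin{thm}[Positivity at the least area]\label{thm-pos}
Let $X$ be a projective manifold, let $\omega$ be an ample class, and
let $m\geq 1$.

\noindent\textbf{1.} Every class $\beta$ with
$\omega\cdot\beta=\Af_m(X,\omega)$ and $c_1(\beta)\geq\max(m,2)$ has
$p_\beta\geq 0$. If $\beta$ is also free, then $p_\beta>0$.

\noindent\textbf{2.} The numbers $A_m(X,\omega)$ and $\Af_m(X,\omega)$
are equal.
\end{thm}

What remains is a question in Mori theory.

\begin{ques}\label{ques-free}
If $H$ is ample and $K_X+H$ is not pseudo-effective, is $X$ covered by
rational curves on which $K_X+H$ is negative?
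\end{ques}

The minimal model program gives such curves on a singular birational
model of $X$. They may pass through the singular points, and then their
strict transforms need not be negative. The next theorem works on $X$
itself.

\begin{thm}[Free curves compute the threshold]\label{thm-free}
Let $X$ be a projective manifold and let $H$ be an ample class.

\noindent\textbf{1.} For every $m\geq 1$,
$m\,T(X,H)\leq\Af_m(X,H)\leq(m+n)\,T(X,H)$.

\noindent\textbf{2.} If $K_X+H$ is not pseudo-effective, then some free
class $\beta$ satisfies $(K_X+H)\cdot\beta<0$.
\end{thm}

The Batyrev-Manin conjecture predicts about $B^a(\log B)^{b-1}$
rational points of height at most $B$, \cite{BM}. The first exponent is
the Fujita invariant. Here is the geometric form of the second,
cf. \cite{LT}.

\begin{defn}[The collapsing face]
Let $X$ be a uniruled projective manifold with ample class $\omega$.
The \textbf{collapsing face} is the set of $\alpha$ in the closed cone
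of movable curve classes in $H_2(X;\RR)$ such that
$(\omega+T(X,\omega)K_X)\cdot\alpha=0$. Its dimension is $b(X,\omega)$.
\end{defn}

\begin{thm}[Invariance of the collapsing face]\label{thm-face}
\textbf{1.} For $X$ and $\omega$ as in the definition, let
$P\subset H_2(X;\RR)$ be the closed convex hull of the classes
$\beta/c_1(\beta)$ with $\beta\in\GG(X)$. The collapsing face is the
cone over the subset of $P$ where $\omega$ is least.

\noindent\textbf{2.} A symplectomorphism between two such manifolds
identifies their collapsing faces. In particular it preserves both $a$
and $b$.
\end{thm}

\section{Approaches to the threshold, point descendants, and free
curves}\label{sec-approaches}

The question of how much of Mori theory is symplectic goes back to Ruan
\cite{RuanRays} and Koll\'ar \cite{KLow}. See \cite{LR} for a survey.
In algebraic families, constancy of $a$ follows from invariance of log
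plurigenera, \cite{HMX}, and Sengupta studied $b$, \cite{Sen}. Those
methods require a holomorphic family joining the two manifolds. Among
recent symplectic results are work of Wu on the Kodaira dimension of
threefolds, \cite{Wu}, and work on rational connectedness for toric and
Fano manifolds, \cite{Tau}, \cite{PD}.

Koll\'ar and Ruan use the free curves of least area. In general these
do not detect the threshold. On $\PP^1\times\PP^k$, give the two lines
areas $1$ and $\lambda$, with $1<\lambda<(k+1)/2$. The class of least
area has $\omega\cdot\beta/c_1(\beta)=1/2$, whereas the threshold is
$\lambda/(k+1)$. So we must use classes of larger area. Their moduli
spaces can have components of excess dimension.

\subsection{Point descendants}
Starr proved that the psi class is ample on the space of curves through
a general point when the free class cannot split off rational curves.
He deduced that $p_\beta>0$ for these classes,
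\cite[Theorem 1.9]{Starr}. This gives the cases $m\leq 2$ of Theorem
\ref{thm-pos}. We also follow \cite[Section 3]{Starr} in passing from a
K\"ahler manifold to the fibers of its rational quotient.

For Fano manifolds of pseudo-index at least $2$, positivity of
descendants in all free degrees is \cite[Proposition 3.1]{OAI}. The
proof forgets every component except the marked one and counts
dimensions. Lemma \ref{lem-bound} adapts that count. On a general $X$
the forgotten components can have negative anticanonical degree, and we
compensate by choosing $\beta$ of least area. Point descendants and a
minimization among free curves are also used in \cite{PD}.

The numbers $A_m$ are modeled on the capacities defined by local
tangency constraints, \cite{CM}, \cite{Siegel}. Chaidez and
Wormleighton compared such capacities with algebraic invariants in the
toric setting, \cite{CW}. We do not use those results.

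\subsection{Free curves}
The case $m=1$ of Theorem \ref{thm-free} follows from \cite{BDPP} and
the theorem of Miyaoka and Mori, \cite{MM}, with the optimal constant
$n+1$ of Jovanovic, Lehmann and Riedl, \cite{JLR}. That case bounds the
area of a rational curve from above. For Question \ref{ques-free} we
must also bound its anticanonical degree from below. One route is to
find free curves in the smooth loci of singular Fano varieties, as Keel
and McKernan did for surfaces, \cite{KM}. Our route avoids singular
models.

As in \cite{MM} and \cite{JLR}, we reduce modulo $p$, fix the images of
$k$ points of a curve, and break off a rational tree at each of them.
The additional observation is that the psi classes at these points are
nef and big. On a family of dimension $km$, this gives
$\psi_1^m\cdots\psi_k^m>0$. So the curve can be broken in such a way
that $\psi_i^{m-1}$ is nonzero on the family of the $i^{\text{th}}$
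tree. This forces free components of total anticanonical degree at
least $m$ into that tree. Each tree uses $m+n$ of the available
parameters, which accounts for the factor $m+n$.

\subsection{Next steps}
We do not prove that the infimum in Theorem \ref{thm-asym} is attained.
We also do not treat the earlier times of the minimal model program,
where the contractions are birational. Our arguments see only curves
through a general point.

\section{Gromov-Witten invariants}\label{sec-GW}

This section collects the standard facts that we need.

\subsection{Free curves}\label{ssec-free}
For the following, see \cite[Sections II.1, II.3, II.7]{Kbook}. Over
any algebraically closed field, a free curve $f$ has $c_1(f)\geq 2$.
The space of morphisms $\PP^1\to X$ with prescribed value at one point
is smooth of dimension $c_1(f)$ at $f$. Over $\CC$, the deformations of
a free curve cover a dense open subset of $X$, and a sum of free
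classes is free. Also over $\CC$, for every ample class and every bound
$B$ there is a dense Zariski open $U\subset X$ with the property
\begin{equation}\label{eq-U}
\text{every rational curve of area at most $B$ that meets $U$ is free.}
\end{equation}

\subsection{Families of stable maps}\label{ssec-fam}
Over any algebraically closed field, stable maps of fixed genus, number
of marked points and degree to a projective variety form a proper
algebraic stack. It has finite stabilizers and a projective coarse
space, \cite{AO}, and it admits a finite surjection from a scheme,
\cite[Theorem 2.7]{EHKV}. So every integral closed substack has a
finite cover by an integral projective variety. A \textbf{family} will
always have an integral projective base $S$.

Suppose that we cut the geometric generic fiber of a family at some
disconnecting nodes, and mark the resulting points. The gluing
morphisms are proper. So, after replacing $S$ by a generically finite
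cover, each piece extends to a family of stable maps, and the original
family is glued from these. We call this \textbf{splitting} the family.
The cotangent line bundle $\psi$ at an original marked point equals the
one on the piece containing that point.

Write $\nu(\psi)$ for the largest $j\geq 0$ such that $\psi^j$ has
nonzero degree on some $j$-dimensional subvariety of $S$. A surjective
base change preserves $\nu(\psi)$. Moreover $\nu(\psi)$ is at most the
dimension of the image of $S$ in the moduli stack.

A \textbf{family of trees based at $x$} is a family of nonconstant,
$2$-pointed, genus $0$ stable maps to $X$ whose first marked point maps
to $x$. For such a family, $\psi$ always refers to the first marked
point.

\subsection{Descendants}\label{ssec-desc}
The numbers $p_\beta$ are invariant under symplectic deformation. On a
projective manifold they are computed by the algebraic virtual class of
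\cite{Beh}, by \cite{LiTian} and \cite{Siebert}. (Genus $0$ descendants
are determined by the primary invariants, \cite{KoM}.) Set
$d=c_1(\beta)\geq 2$, and let $M_{\beta,x}$ be the fiber over $x$ of the
first evaluation map $\M_{0,2}(X,\beta)\to X$. Its virtual dimension is
$d-1$. The string equation gives
\begin{equation}\label{eq-string}
p_\beta=\langle\tau_{d-1}(\pt),1\rangle^X_{0,\beta}
=\int_{[M_{\beta,x}]^{\mathrm{vir}}}\psi^{d-1}.
\end{equation}
On the open substack of free maps with irreducible domain, the virtual
class restricts to the fundamental class.

A compact K\"ahler manifold has a rational quotient
$X\dashrightarrow Q$, \cite{Ca}. It is a proper holomorphic submersion
over a dense Zariski open subset of $Q$, with rationally connected
fibers. These fibers are projective and simply connected, and they have
$h^{2,0}=0$. A very general fiber contains every rational curve that
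meets it. The base $Q$ is bimeromorphic to a compact K\"ahler manifold,
and it is not uniruled, by \cite{GHS}.

\begin{lem}\label{lem-fiber}
Let $X$ be uniruled and let $F$ be a very general fiber of its rational
quotient. Then $K_F=K_X|_F$, and $p_\beta(X)$ is the sum of
$p_\gamma(F)$ over the classes $\gamma\in H_2(F;\ZZ)$ mapping to
$\beta$.
\end{lem}

\begin{proof}
The normal bundle of $F$ is trivial, which gives the first claim.
Choose $x\in F$. Every genus $0$ stable map $(C,q_1,q_2,f)$ with
$f(q_1)=x$ factors through $F$. The quotient of $f^*T_X(-q_1)$ by
$f^*T_F(-q_1)$ is a sum of copies of $\OO_C(-q_1)$, and so it has no
cohomology. Thus the spaces of stable maps based at $x$ for $X$ and for
$F$ coincide, together with their deformation and obstruction theories.
Now apply \eqref{eq-string}. The sum is finite since the area is fixed.
\end{proof}

\section{Positivity of the Psi Class}\label{sec-psi}

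In this section the ground field is algebraically closed, of any
characteristic. The variety $X$ is smooth and projective, and areas are
measured by a fixed ample class $\omega$. Curve classes are homology
classes over $\CC$, and numerical classes otherwise.

\begin{lem}\label{lem-nef}
Consider a family of pointed stable maps to a projective variety in
which every contracted component is a smooth rational curve. If a
marked section $\sigma$ maps to a single point, then $\psi$ at $\sigma$
is nef.
\end{lem}

\begin{proof}
We may assume that the base is a smooth projective curve. Suppose first
that the component of the generic fiber containing $\sigma$ is
contracted. Splitting it off gives a family of stable pointed curves of
genus $0$. The psi classes on $\M_{0,l}$ are globally generated, so
$\deg\psi\geq 0$.

Otherwise, let $\Sigma$ be a resolution of the component of the total
space containing $\sigma$. The total space is smooth along $\sigma$, so
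we may take the resolution to be an isomorphism there. Then
$\sigma^2=-\deg\psi$. An ample class on the target pulls back to a nef
class $L$ on $\Sigma$. It has positive degree on a general fiber, and
$L\cdot\sigma=0$. If $\sigma^2$ were positive, the Hodge index theorem
would give $L^2<0$, which is impossible for a nef class.
\end{proof}

The next lemma says that a high power of $\psi$ can be nonzero only if
the trees contain enough free components.

\begin{lem}\label{lem-bound}
Let $U\subset X$ be an open subset satisfying \eqref{eq-U}, and let
$x\in U$. Consider a family of trees based at $x$, of area at most $B$.
In a general member, let $R_0$ be the component with the first marked
point. It is constant or free. There are distinct further components
$R_1,\dots,R_u$, with $u\geq 0$, each of them free, such that
$$
\sum_{j=0}^u c_1(R_j)\ \geq\ \nu(\psi)+1+u.
$$
\end{lem}

\begin{proof}
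The map $f_0:R_0\to X$ passes through $x$, so it is constant or free by
\eqref{eq-U}. The rest of the domain consists of branches, each
attached to $R_0$ at one node. A branch carries at most one marked
point, so by stability it has a nonconstant component. Let $u$ be the
number of branches that contain a free component, and choose one such
component $R_j$ in each of these branches.

Consider any other branch. The image of its node lies on one of its
nonconstant components. That component is not free, so it is disjoint
from $U$. Thus the node lies in $f_0^{-1}(X\setminus U)$. This set is
finite, and it is empty if $f_0$ is constant.

Split off $R_0$ with all of its special points. We bound the dimension
of the image of the base in the corresponding moduli stack. Put the
first marked point at $\infty\in\PP^1$. The map $f_0$, with
$f_0(\infty)=x$, depends on at most $c_1(R_0)$ parameters. The nodes of
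the $u$ chosen branches give at most $u$ more parameters. The second
marked point gives at most one more. The remaining nodes have only
finitely many positions. The $2$-dimensional group of affine
transformations acts on these data, with finite stabilizers by
stability. Therefore
$$
\nu(\psi)\leq c_1(R_0)+u-1.
$$
Since $c_1(R_j)\geq 2$ for $j\geq 1$, the lemma follows.
\end{proof}

Families with large $\nu(\psi)$ come from the following form of
bend-and-break.

\begin{prop}\label{prop-break}
Let $k,m\geq 1$. Let $C$ be a smooth, connected, projective curve with
distinct points $t_1,\dots,t_k$, and let $x_1,\dots,x_k\in X$. Let
$Z\subset\Hom(C,X)$ be an irreducible, locally closed subset of
dimension $km$, whose members have class $\gamma$ and send each $t_i$
to $x_i$. Then for some $i$ there is a family of trees based at $x_i$,
of some class $\beta$, such that
$$
\nu(\psi)\geq m-1,\qquad
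\omega\cdot\beta\leq\frac{\omega\cdot\gamma}{k},
$$
and $\gamma-\beta$ is zero or effective.
\end{prop}

\begin{proof}
Let $g$ be the genus of $C$. The graph of a member of $Z$, marked at
$t_1,\dots,t_k$, is a stable map of genus $g$ to $C\times X$. Distinct
members give distinct stable maps. A finite cover of the closure of
this locus is a family $\mathcal{C}\to S$ with $\dim S=km$. Its
$i^{\text{th}}$ section $\sigma_i$ maps to the point $(t_i,x_i)$. Let
$\psi_i$ be the cotangent line bundle at $\sigma_i$.

Every fiber of $\mathcal{C}$ has arithmetic genus $g$ and degree one
over $C$. So it is a copy of $C$ with trees of rational curves
attached, each tree lying over a single point of $C$. By Lemma
\ref{lem-nef}, every $\psi_i$ is nef.

We claim that $\psi_i$ is also big. Fix a nonzero cotangent vector of
$C$ at $t_i$. Its pullback along $\sigma_i$ is a section $\delta_i$ of
$\psi_i$. This section vanishes exactly where the $i^{\text{th}}$
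marked point lies on a tree. Over the open set
$S_i=\{\delta_i\neq 0\}$, the map $\mathcal{C}\to C\times S$ is
\'etale along $\sigma_i$. So for every $N$, taking the $N$-jet at
$\sigma_i$ defines a morphism from $S_i$ to the affine scheme of
$N$-jets of maps $(C,t_i)\to(X,x_i)$. The members of $Z$ have bounded
degree, so for large $N$ they have distinct $N$-jets. This morphism is
then generically finite onto its image. Its coordinates are regular
functions on $S_i$. Hence, for large $l$, they have the form
$s/\delta_i^l$ with $s\in H^0(S,\psi_i^{\otimes l})$. This proves the
claim.

A top intersection number of nef and big classes is positive. Indeed,
write each factor in turn as an ample class plus an effective class,
and discard the effective part. Therefore
$$
\int_S\psi_1^m\cdots\psi_k^m>0.
$$
Now treat the indices $i=1,\dots,k$ in order. If $\delta_i$ vanishes
identically on the current base, change nothing. Otherwise, lower the
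exponent of $\psi_i$ by one, and replace the base by a component of the
zero divisor of $\delta_i$ on which the new product is positive. At the
end we have a subvariety $S'\subset S$ on which every $\delta_i$
vanishes, and
$$
\int_{S'}\psi_1^{m_1}\cdots\psi_k^{m_k}>0,\qquad m_i\in\{m-1,m\}.
$$
In particular $\nu(\psi_i|_{S'})\geq m-1$ for every $i$.

In the generic fiber over $S'$, the $i^{\text{th}}$ marked point lies
on a tree attached to $C$ at $t_i$. These $k$ trees are disjoint, and
each contains exactly one marked point. Their areas in $X$ add up to at
most $\omega\cdot\gamma$. Split off a tree of least area, taking its
node as the second marked point. This is the required family. The other
components of the fiber have total class $\gamma-\beta$ in $X$.
\end{proof}

\section{Proof of Theorem \ref{thm-pos}}\label{sec-pos}

First let $\beta\in\GG(X)$ with $d=c_1(\beta)\geq m$. Choose $U$ as in
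\eqref{eq-U} for the bound $\omega\cdot\beta$, and choose $x\in U$. By
\eqref{eq-string}, $\psi^{d-1}$ has nonzero degree on some integral
substack of $M_{\beta,x}$ of dimension $d-1$. Apply Lemma
\ref{lem-bound} to it. The sum of the classes of $R_0,\dots,R_u$ has
anticanonical degree at least $d$. It is therefore nonzero, and so it
is a free class. Its area is at most $\omega\cdot\beta$. This proves
\begin{equation}\label{eq-easy}
\Af_m(X,\omega)\leq A_m(X,\omega).
\end{equation}
If there are no free curves, the theorem follows. So assume that
$A=\Af_m(X,\omega)$ is finite, and choose $U$ as in \eqref{eq-U} for
the bound $A$.

\begin{lem}\label{lem-irred}
Let $\beta$ have area $A$, with $d=c_1(\beta)\geq\max(m,2)$. Consider a
family of trees of class $\beta$ based at a point of $U$. If
$\nu(\psi)\geq d-1$, then its general member has irreducible domain.
\end{lem}

\begin{proof}
Let $\beta'$ be the sum of the classes of the components
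$R_0,\dots,R_u$ from Lemma \ref{lem-bound}. Then
$c_1(\beta')\geq d+u\geq m$, and $\beta'$ is free. By the definition of
$A$, the area of $\beta'$ is at least $A$. So the domain has no
nonconstant components besides the $R_j$, and $\beta'=\beta$. Now
$d\geq d+u$ gives $u=0$. Every branch attached to $R_0$ would contain a
nonconstant component, so there are no branches.
\end{proof}

Let $\beta$ be as in the lemma, and let $x\in U$. By \eqref{eq-U}, the
maps in $M_{\beta,x}$ with irreducible domain are free. They form a
smooth open substack, which is empty or of pure dimension $d-1$. Let
$M_1,\dots,M_s$ be the closures of its components. The difference
$[M_{\beta,x}]^{\mathrm{vir}}-\sum_j[M_j]$ is represented by a
$(d-1)$-cycle supported on maps with reducible domain. By Lemma
\ref{lem-irred}, $\psi^{d-1}$ has degree zero on every component of
this cycle. Hence
\begin{equation}\label{eq-sum}
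p_\beta=\sum_{j=1}^s\int_{M_j}\psi^{d-1}.
\end{equation}
Every term is nonnegative by Lemma \ref{lem-nef}.

Suppose now that $\beta$ is free, and choose $x\in U$ on a free curve
of class $\beta$. The morphisms $\PP^1\to X$ of class $\beta$ sending
$\infty$ to $x$ form a nonempty smooth scheme of dimension $d$. Apply
Proposition \ref{prop-break} to one of its components, with $k=1$ and
with $d$ in place of $m$. We get a family of trees based at $x$ with
$\nu(\psi)\geq d-1$. Its class $\beta''$ is such that $\beta-\beta''$
is zero or effective.

By Lemma \ref{lem-bound}, these trees contain free components of total
anticanonical degree at least $d\geq m$. So
$\omega\cdot\beta''\geq A$, which forces $\beta''=\beta$. By Lemma
\ref{lem-irred}, the family maps into some $M_j$. Since
$\nu(\psi)\geq d-1=\dim M_j$, the corresponding term of \eqref{eq-sum}
is nonzero. Thus $p_\beta>0$, which proves Part 1.

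There are only finitely many free classes of bounded area. So some free
$\beta$ has area $A$ and $c_1(\beta)\geq m$. Part 1 then gives
$A_m(X,\omega)\leq A$. With \eqref{eq-easy}, this proves Part 2. \qed

\section{Proof of Theorem \ref{thm-free}}\label{sec-free}

\noindent\textbf{1.} A pseudo-effective class is nonnegative on every
free curve. So if $H+tK_X$ is pseudo-effective, then every free $\beta$
with $c_1(\beta)\geq m$ has $H\cdot\beta\geq tm$. This is the first
inequality.

For the second, we may assume that $K_X$ is not pseudo-effective. First
let $H$ be the class of an ample line bundle. Fix $t>T(X,H)$ and set
$B=(m+n)t$. It suffices to find free curves whose anticanonical degrees
add up to at least $m$ and whose $H$-degrees add up to at most $B$.

By \cite{BDPP}, a divisor class that is not pseudo-effective is
negative on the members of some covering family of irreducible curves.
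Apply this to $H+tK_X$, and choose $U$ as in \eqref{eq-U} for $H$ and
$B$. We get a morphism $f:C\to X$ from a smooth projective curve, say
of genus $g$, whose image meets $U$. Its degrees $h=\deg f^*H$ and
$d=-\deg f^*K_X$ satisfy
$$
0<h<td.
$$

Spread out $X$, $H$, $U$, $C$ and $f$ over a finitely generated subring
$\Lambda\subset\CC$. After localizing $\Lambda$, we may assume that
$X_\Lambda$ and $C_\Lambda$ are smooth and projective with connected
geometric fibers, that $H$ is relatively ample, and that $f$ meets $U$
in every fiber.

The rational curves of $H$-degree at most $B$ that are not free form a
scheme $N$ of finite type over $\Lambda$. The inverse image of
$U_\Lambda$ under the evaluation map $\PP^1\times N\to X_\Lambda$ has
empty generic fiber, by \eqref{eq-U}. After localizing $\Lambda$ again,
this inverse image is empty. So \eqref{eq-U} holds in every geometric
fiber.

Pass to a geometric fiber of characteristic $p>0$. Precompose $f$ with
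a Frobenius morphism of large degree $q$. The new domain again has
genus $g$, and the new degrees are $qh$ and $qd$. Set
$$
k=\left\lfloor\frac{qd-ng}{m+n}\right\rfloor,
$$
and choose $k$ distinct points of the domain that map into $U$. By
\cite[Theorem II.1.7]{Kbook}, the scheme of morphisms with the same
values at these points has local dimension at least
$$
qd+n(1-g)-nk\ \geq\ km.
$$
Choose an irreducible, locally closed subset of dimension $km$ in a
component through our morphism. Proposition \ref{prop-break} gives a
family of trees based at a point of $U$, with $\nu(\psi)\geq m-1$ and
with $H$-degree at most $qh/k$.

As $q$ grows, $qh/k$ tends to $(m+n)h/d$, which is less than $B$. So
for large $q$, Lemma \ref{lem-bound} applies. It gives free curves in
characteristic $p$ of total anticanonical degree at least $m$ and total
$H$-degree at most $B$.

The free curves form an open subscheme of
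$\Hom_\Lambda(\PP^1,X_\Lambda)$ that is smooth over $\Lambda$. Each of
its connected components therefore has nonempty generic fiber. So every
one of the curves just found gives a free curve over $\CC$ with the
same degrees against $H$ and $K_X$. Adding their classes, we get
$\Af_m(X,H)\leq(m+n)t$. Now let $t$ decrease to $T(X,H)$.

By homogeneity, the inequality holds for all rational ample classes. As
functions of $H$ on the ample cone, both $\Af_m(X,H)$ and $T(X,H)$ are
finite and concave, hence continuous. So the inequality holds for all
ample classes.

\medskip\noindent\textbf{2.} The hypothesis says that $T=T(X,H)<1$.
Choose $m>nT/(1-T)$. By Part 1 there is a free class $\beta$ with
$H\cdot\beta\leq(m+n)T<m\leq c_1(\beta)$. \qed

\section{Proof of Theorems \ref{thm-inv}, \ref{thm-asym} and
\ref{thm-face}}\label{sec-main}

For a projective manifold with an ample class, Theorems \ref{thm-pos}
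and \ref{thm-free} already give $mT\leq A_m\leq(m+n)T$. The general
case needs Theorem \ref{thm-known} and one further result, which we
state only in the case that we use.

\begin{thm}\cite[Theorem 5.2]{CH}\label{thm-CH}
Let $Y\to Q$ be a surjective holomorphic map of compact K\"ahler
manifolds whose general fiber $F$ is connected and rationally
connected. Let $\alpha$ be a K\"ahler class on $Y$. If $K_F+\alpha|_F$
is pseudo-effective, then $K_{Y/Q}+\alpha$ is pseudo-effective.
\end{thm}

It is enough to check the hypothesis on very general fibers. Indeed,
locally on the base, $\alpha|_F$ is the restriction of a real
combination of line bundles, and $h^0$ is upper semicontinuous.

\begin{proof}[Proof of Theorem \ref{thm-asym}]
If $X$ is not uniruled, then no rational curve passes through a very
general point. So $\GG(X)$ is empty. Also $T(X,\omega)=\infty$ by
Theorem \ref{thm-known}, and both parts hold. Assume from now on that
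$X$ is uniruled.

\medskip\noindent\textbf{1.} Let $F$ be a very general fiber of the
rational quotient, and let $r\leq n$ be its dimension. Since
$h^{2,0}(F)=0$, the class $\omega|_F$ is an ample class. We claim that
\begin{equation}\label{eq-fiber}
A_m(X,\omega)=A_m(F,\omega|_F).
\end{equation}
Lemma \ref{lem-fiber} gives the inequality $\geq$. For the other
inequality, take a free class $\gamma$ on $F$ of least area subject to
$c_1(\gamma)\geq m$, and let $\beta$ be its image in $H_2(X;\ZZ)$.
Every class on $F$ mapping to $\beta$ has the same area and
anticanonical degree as $\gamma$. By Theorem \ref{thm-pos}, all terms
of the sum in Lemma \ref{lem-fiber} are nonnegative, and the term
$p_\gamma(F)$ is positive. So $\beta\in\GG(X)$, which proves
\eqref{eq-fiber}.

Write $T_F=T(F,\omega|_F)$. Theorems \ref{thm-pos} and \ref{thm-free},
applied to $F$, now give
$$
m\,T_F\leq A_m(X,\omega)\leq(m+r)\,T_F.
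$$
In particular $T_F$ is the same for all very general fibers. It remains
to show that $T(X,\omega)=T_F$.

A closed positive $(1,1)$-current on $X$ restricts to almost every
fiber. So if $\omega+tK_X$ is pseudo-effective, then $t\leq T_F$.

Conversely, choose a compact K\"ahler model $Q$ of the base. Choose a
K\"ahler modification $\mu:Y\to X$, an isomorphism near the general
fiber, such that $Y\to Q$ is holomorphic. Let $\eta$ be a K\"ahler
class on $Y$. For $\epsilon>0$, the class
$\alpha=T_F^{-1}\mu^*\omega+\epsilon\eta$ is K\"ahler, and
$K_F+\alpha|_F$ is pseudo-effective. By Theorem \ref{thm-CH},
$K_{Y/Q}+\alpha$ is pseudo-effective. Since $Q$ is not uniruled, $K_Q$
is pseudo-effective by Theorem \ref{thm-known}. Hence $K_Y+\alpha$ is
pseudo-effective. Push forward to $X$ and let $\epsilon$ tend to zero.
This shows that $\omega+T_FK_X$ is pseudo-effective, so
$T(X,\omega)\geq T_F$.

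\medskip\noindent\textbf{2.} The formula for the limit follows from
Part 1. Write $T=T(X,\omega)$. If $\beta\in\GG(X)$ and $d=c_1(\beta)$,
then $\omega\cdot\beta\geq A_d\geq dT$. On the other hand, a class
attaining $A_m$ has $\omega\cdot\beta/c_1(\beta)\leq(m+n)T/m$. So the
infimum equals $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-inv}]
\textbf{1.} A symplectomorphism preserves areas, the first Chern class
and the set $\GG$. Apply Theorem \ref{thm-asym}.

\medskip\noindent\textbf{2.} The class $K_X+\omega$ is pseudo-effective
if and only if $T(X,\omega)\geq 1$. If it is big, then $T(X,\omega)>1$,
because the big cone is open. Conversely, if $\omega+tK_X$ is
pseudo-effective for some $t>1$, then
$$
K_X+\omega=(1-t^{-1})\,\omega+t^{-1}(\omega+tK_X)
$$
is big. So Part 2 follows from Part 1.

\medskip\noindent\textbf{3.} Trivialize the family locally as a family
of smooth manifolds. The set $\GG=\GG(X_s)$ is independent of $s$. If
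it is empty, the threshold is always $\infty$. Otherwise consider the
concave function
$$
\tau(\theta)=\inf_{\beta\in\GG}\frac{\theta\cdot\beta}{c_1(\beta)},
\qquad\theta\in H^2(X_s;\RR).
$$
Every class near $\omega_s$ contains a form taming the complex
structure of $X_s$. Such a class is positive on $\GG$, whose elements
are classes of holomorphic curves in $X_s$. So $\tau$ is finite near
$\omega_s$, and hence continuous there. By Theorem \ref{thm-asym},
$T(X_s,\omega_s)=\tau(\omega_s)$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-face}]
\textbf{1.} We work in the span of the curve classes in $H_2(X;\RR)$,
which is dual to $N^1(X)$. Let $\NE$ be the closed cone of curves, and
let $P'$ be the set of $\alpha$ in the closed movable cone with
$c_1(\alpha)=1$. Both $P$ and $P'$ are closed convex subsets of $\NE$.
Since $\NE$ contains no line, the sets $P+\NE$ and $P'+\NE$ are closed.

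Every ample class $\theta$ has infimum $T(X,\theta)$ on each of these
two sets. For $P$ this is Theorem \ref{thm-asym}. For $P'$ it is the
duality between pseudo-effective divisors and movable curves,
\cite{BDPP}.

We claim that $P+\NE=P'+\NE$. Otherwise, some point $\alpha$ of one set
lies outside the other set, which we call $W$. Choose
$\theta_0\in N^1(X)$ with $\theta_0\cdot\alpha<\inf_W\theta_0$. Since
$W+\NE=W$, the class $\theta_0$ is nef. Since $\omega$ is nonnegative
on $W$, the ample class $\theta_0+\epsilon\omega$ satisfies the same
strict inequality for small $\epsilon>0$. This contradicts the equality
of the infima.

The class $\omega$ is positive on $\NE\setminus\{0\}$. So its
minimizers on this common set are its minimizers on $P$, and they are
also its minimizers on $P'$. The latter are the movable classes
$\alpha$ with $c_1(\alpha)=1$ and $\omega\cdot\alpha=T(X,\omega)$.
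Every nonzero element of the collapsing face has positive area, hence
positive anticanonical degree. So the collapsing face is the cone over
these minimizers.

\medskip\noindent\textbf{2.} A symplectomorphism preserves $P$ and
$\omega$, so it preserves the collapsing face and $b$. It preserves $a$
by Theorem \ref{thm-inv}.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[AO01]{AO} D. Abramovich and F. Oort, \emph{Stable maps and
Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001),
89--100.

\bibitem[BM90]{BM} V. Batyrev and Yu. Manin, \emph{Sur le nombre des
points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques},
Math. Ann. 286 (1990), 27--43.

\bibitem[Beh97]{Beh} K. Behrend, \emph{Gromov-Witten invariants in
algebraic geometry}, Invent. Math. 127 (1997), 601--617.

\bibitem[BCHM10]{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan,
\emph{Existence of minimal models for varieties of log general type},
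J. Amer. Math. Soc. 23 (2010), 405--468.

\bibitem[BDPP13]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u{a}un and
T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler
manifold and varieties of negative Kodaira dimension}, J. Algebraic
Geom. 22 (2013), 201--248.

\bibitem[Cam92]{Ca} F. Campana, \emph{Connexit\'e rationnelle des
vari\'et\'es de Fano}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992),
539--545.

\bibitem[CH20]{CH} J. Cao and A. H\"oring, \emph{Rational curves on
compact K\"ahler manifolds}, J. Differential Geom. 114 (2020), 1--39.

\bibitem[CW21]{CW} J. Chaidez and B. Wormleighton, \emph{Lattice
formulas for rational SFT capacities}, preprint, 2021.

\bibitem[CM18]{CM} K. Cieliebak and K. Mohnke, \emph{Punctured
holomorphic curves and Lagrangian embeddings}, Invent. Math. 212
(2018), 213--295.

\bibitem[EHKV01]{EHKV} D. Edidin, B. Hassett, A. Kresch and A. Vistoli,
\emph{Brauer groups and quotient stacks}, Amer. J. Math. 123 (2001),
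761--777.

\bibitem[GHS03]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families
of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003),
57--67.

\bibitem[HMX13]{HMX} C. Hacon, J. McKernan and C. Xu, \emph{On the
birational automorphisms of varieties of general type}, Ann. of Math.
177 (2013), 1077--1111.

\bibitem[JLR25]{JLR} E. Jovanovic, B. Lehmann and E. Riedl,
\emph{Optimal bounds in bend-and-break}, preprint, 2025.

\bibitem[KM99]{KM} S. Keel and J. McKernan, \emph{Rational curves on
quasi-projective surfaces}, Mem. Amer. Math. Soc. 140 (1999), no. 669.

\bibitem[Kol96]{Kbook} J. Koll\'ar, \emph{Rational curves on algebraic
varieties}, Springer, 1996.

\bibitem[Kol98]{KLow} J. Koll\'ar, \emph{Low degree polynomial
equations: arithmetic, geometry and topology}, Progr. Math. 168 (1998),
255--288.

\bibitem[KoM98]{KoM} M. Kontsevich and Yu. Manin, \emph{Relations
between the correlators of the topological sigma-model coupled to
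gravity}, Comm. Math. Phys. 196 (1998), 385--398.

\bibitem[LeT19]{LT} B. Lehmann and S. Tanimoto, \emph{Geometric Manin's
conjecture and rational curves}, Compos. Math. 155 (2019), 833--862.

\bibitem[LiT99]{LiTian} J. Li and G. Tian, \emph{Comparison of
algebraic and symplectic Gromov-Witten invariants}, Asian J. Math. 3
(1999), 689--728.

\bibitem[LR09]{LR} T.-J. Li and Y. Ruan, \emph{Symplectic birational
geometry}, CRM Proc. Lecture Notes 49 (2009), 307--326.

\bibitem[MM86]{MM} Y. Miyaoka and S. Mori, \emph{A numerical criterion
for uniruledness}, Ann. of Math. 124 (1986), 65--69.

\bibitem[OAI26]{OAI} OpenAI, \emph{The generalized Mukai conjecture},
preprint, September 2026, github.com/openai/math.

\bibitem[Ou25]{Ou} W. Ou, \emph{A characterization of uniruled compact
K\"ahler manifolds}, arXiv:2501.18088.

\bibitem[PD26]{PD} \emph{Point descendants and symplectic
deformations}, arXiv:2612.42605.

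\bibitem[Rua93]{RuanRays} Y. Ruan, \emph{Symplectic topology and
extremal rays}, Geom. Funct. Anal. 3 (1993), 395--430.

\bibitem[Rua99]{Ruan} Y. Ruan, \emph{Virtual neighborhoods and
pseudo-holomorphic curves}, Turkish J. Math. 23 (1999), 161--231.

\bibitem[Sen19]{Sen} A. K. Sengupta, \emph{Manin's $b$-constant in
families}, Algebra Number Theory 13 (2019), 1893--1905.

\bibitem[Sie99]{Siebert} B. Siebert, \emph{Algebraic and symplectic
Gromov-Witten invariants coincide}, Ann. Inst. Fourier 49 (1999),
1743--1795.

\bibitem[Sgl19]{Siegel} K. Siegel, \emph{Higher symplectic capacities},
arXiv:1902.01490.

\bibitem[ST17]{ST} J. Song and G. Tian, \emph{The K\"ahler-Ricci flow
through singularities}, Invent. Math. 207 (2017), 519--595.

\bibitem[Sta18]{Starr} J. M. Starr, \emph{Symplectic invariance of
rational surfaces on K\"ahler manifolds}, arXiv preprint, March 2018.

\bibitem[Tau26]{Tau} N. Tausik, \emph{Gromov-Witten nonvanishing and
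symplectic deformations of toric varieties}, arXiv:2611.13422.

\bibitem[Wu26]{Wu} J. Wu, \emph{On the symplectic deformation
invariance of Kodaira dimension for threefolds}, arXiv:2611.37066.

\end{thebibliography}

\end{document}
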